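# The giant cluster of the hard-sphere gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join two particles of a gas if they have collided by time $t$. Gabrielov, Keilis-Borok, Sinai and Zaliapin observed numerically that a giant cluster appears at a critical time, at which cluster sizes follow a power law with exponent $5/2$. We prove this for Newtonian hard spheres at equilibrium, in the Boltzmann–Grad limit and in every dimension $d\ge2$. The giant cluster is unique and appears strictly before the mean free time. The critical behaviour comes from the rank-one blow-up of a Riccati equation, a mechanism used by Franco and Kepka for rouleau formation.

## 1. Introduction

Consider $N$ hard spheres of diameter $\varepsilon$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$. The initial state has the Gibbs law $P_N$: positions are uniform subject to non-overlap, and velocities are independent with the standard Gaussian density $M$. The motion is deterministic. We take the Boltzmann–Grad limit $N\to\infty$, $N\varepsilon^{d-1}\to1$.

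Join two spheres if they collide during $[0,t]$. The connected components are the *$t$-clusters*, a notion going back to Bogolyubov and Sinai.

### Previous results

- Gabrielov, Keilis-Borok, Sinai and Zaliapin [10] found the transition in simulations, with the size law $k^{-5/2}e^{-k/\gamma(t)}$. See [14, 13] for later simulations.
- Patterson, Simonella and Wagner [15] derived a formula for the limiting cluster densities heuristically and posed its proof as an open problem. They found the transition in this formula for Maxwell molecules, where it reduces to the Erdős–Rényi formula.
- Bodineau, Gallagher, Saint-Raymond and Simonella [5] proved the formula for hard spheres, also out of equilibrium, but only for short times, before any transition.
- Heydecker and Patterson [11] proved the transition for Kac's stochastic model with the finite-rank collision rate $|v-v_*|^2$. For that model they verified the conjecture of [16] that it occurs strictly before the mean free time.

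The long-time results [3, 4, 6, 17] concern marginals or backward clusters and do not detect this transition. To my knowledge, neither a giant cluster nor the exponent $5/2$ had been established for hard spheres.

### New results

A collision with unit normal $\omega$ maps $(v,v_*)$ to
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .$$
Put $B=B(v-v_*,\omega)=((v-v_*)\cdot\omega)_+$. Then $\int B\,d\omega=\kappa|v-v_*|$, where $\kappa$ is the volume of the unit ball of $\mathbb R^{d-1}$. Define
$$\langle f,g\rangle=\int fgM\,dv,\qquad Kg(v)=\kappa\int|v-v_*|\,g(v_*)M(v_*)\,dv_*,\qquad \nu=K1 .$$
The mean free time is $\tau=1/\langle\nu,1\rangle$.

A *history* $H$ of size $|H|=k$ consists of $k$ initial velocities and a tree on $\{1,\dots,k\}$. Each edge $ij$, $i<j$, carries a time $t_{ij}\in(0,t)$ and a normal $\omega_{ij}$. At time $t_{ij}$ the collision rule is applied to $(v_i,v_j)$. Histories carry the measure
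$$d\mathfrak n_t=\frac1{k!}\,e^{-\sum_i\int_0^t\nu(v_i(s))ds}\prod_iM(v_i(0))\,dv_i(0)\prod_{ij}B\big(v_i(t_{ij}^-)-v_j(t_{ij}^-),\omega_{ij}\big)\,dt_{ij}\,d\omega_{ij}.\tag{1}$$
This is the formula of [15] at equilibrium. Set
$$n_k(t)=\mathfrak n_t(|H|=k),\qquad\rho(t)=1-\sum_kk\,n_k(t),\qquad H(g)=\sum_ig(v_i(t)).$$

**Theorem A.** *Fix any $t>0$. Let $N_k(t)$ be the number of $t$-clusters of size $k$, and let $L_1(t)\ge L_2(t)$ be the two largest cluster sizes. Then, in probability,*
$$N_k(t)/N\to n_k(t),\qquad L_1(t)/N\to\rho(t),\qquad L_2(t)/N\to0 .$$

**Theorem B.** *There are constants $t_c,b>0$ and a positive function $\theta\in L^2(M)$ with $\langle\theta,K\theta\rangle=1$ such that the following hold, with $A=\langle\theta,1\rangle^2$.*

1. *The function $\rho$ is continuous, and $\rho(t)>0$ if and only if $t>t_c$. Moreover*
$$\frac1{\kappa\sqrt{2d}}\le t_c<\tau,\qquad\rho(t)=4Ab\,(t-t_c)+O((t-t_c)^2)\quad\text{as }t\downarrow t_c .$$
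2. *For bounded measurable $f,g$, as $t\uparrow t_c$,*
$$\int H(f)H(g)\,d\mathfrak n_t=\frac{\langle\theta,f\rangle\langle\theta,g\rangle}{t_c-t}+O(1).$$
3. *Uniformly for $t$ in a neighbourhood of $t_c$,*
$$n_k(t)=c(t)\,k^{-5/2}e^{-k\psi(t)}\big(1+O(1/k)\big).$$
*Here $c$ and $\psi$ are analytic, $c(t_c)=A\sqrt{b/\pi}$, and $\psi(t)=b(t-t_c)^2+O(|t-t_c|^3)$.*

The time $t_c$ is characterized by an eigenvalue problem in Section 5. Part 1 gives $0.886\,\tau<t_c<\tau$ for discs and $0.921\,\tau<t_c<\tau$ for $d=3$.

Part 2 is a localization statement. Its left side stays bounded when $f=g$ and $\langle\theta,g\rangle=0$, while $\sum k^2n_k$ diverges. So the velocity distribution of large clusters concentrates on $\theta M/\langle\theta,1\rangle$.

Part 3 is the law observed in [10]. It gives convergence to the self-similar profile $x^{-5/2}e^{-bx}$ in the variable $x=k(t-t_c)^2$.

We do not treat non-equilibrium data, reflecting walls, or the critical window at finite $N$.

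### Method

Franco and Kepka [9] study two-component coagulation with a bilinear rate and a bounded shift at each merger. Their second moments solve a matrix Riccati equation. Comparing Laurent coefficients shows that the blow-up is a simple pole of rank one. This yields localization and a one-dimensional self-similar limit.

Collision clusters have the same structure in infinite dimensions. The components are velocities, the bilinear rate is $K$, and the shift is the collision itself. Section 6 carries out their argument in this setting.

Two further arguments connect this to the deterministic gas. Section 3 computes, for all times, the probability that the gas avoids given paths. Section 7 shows, by inserting a single sphere, that the large clusters form one giant.

## 2. Preliminaries

Let $dQ=B\,M(v)M(v_*)\,dv\,dv_*\,d\omega$, and write
$$\Delta g=g(v')+g(v_*')-g(v)-g(v_*),\qquad\mathcal Lg=\iint\Delta g\,B\,M(v_*)\,dv_*\,d\omega .$$
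A *segment* is a path $s\mapsto y+sw\in\mathbb T^d$ defined on a closed time interval $I$. Two segments *meet* if they are at the same place at the same time. We use three elementary facts.

**(F1)** $Q$ is invariant under exchange of the particles and under $(v,v_*,\omega)\mapsto(v',v_*',-\omega)$. Hence $\int\Delta g\,dQ=0$ and $\langle g,\mathcal Lg\rangle=-\frac14\int(\Delta g)^2dQ$.

**(F2)** Fix $v$. If $(v_*,\omega)$ has a density, so does the difference of any two of $v,v_*,v',v_*'$. Up to sign, these differences are $v_*-v$, its reflection, and its projections on $\omega$ and $\omega^\perp$. For Gaussian $v_*-v$ and uniform $\omega$, each is rotation invariant and its length has a density.

**(F3)** Fix a space-time point and a segment. For almost every velocity, the line through the point with that velocity meets the segment at no other time. The exceptional velocities lie on countably many smooth curves.

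### The gas

A state is *regular* on a time interval if the spheres do not overlap, there are finitely many contacts, and no sphere touches two others at once. Almost every non-overlapping state is regular [2]. The flow $\Phi$, translations and velocity reversal preserve $P_N$.

For fixed $k$ and $F\ge0$, the definition of $P_N$ gives
$$E_NF=a_{N,k}\int E_{N-k}\big[F(Z\cup\mathbf z)\,1_{\text{no overlap}}\big]M^{\otimes k}dZ,\qquad1\le a_{N,k}\to1.\tag{2}$$
Here $Z$ is the state of the first $k$ spheres and $\mathbf z$ that of the others. The convergence holds because $N\varepsilon^d\to0$.

For a finite family $\Gamma$ of segments, put $\Lambda(\Gamma)=\sum\nu(w)|I|$. Call $\Gamma$ *transversal* if any two of its segments meet at finitely many times. A state *avoids* $\Gamma$ if it is regular and its centres stay at distance greater than $\varepsilon$ from the segments. The segments do not act on the spheres.

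**Lemma 1.** $P_N(\text{the gas does not avoid }\Gamma)\le N\varepsilon^{d-1}\Lambda(\Gamma)+CN\varepsilon^d\,\#\Gamma$.

*Proof.* Translate the gas by a uniform vector. The translations that bring sphere $i$ within $\varepsilon$ of a given segment form the $\varepsilon$-neighbourhood of a polygonal path. Its volume is at most $C\varepsilon^d+\kappa\varepsilon^{d-1}\int_I|v_i(s)-w|\,ds$. Each $v_i(s)$ has law $M$. Take expectations and sum. ∎

### Histories as a branching process

The collisions and free flights of a history form a tree, with four flights at each collision. Fix this tree and the collision times, and choose a root flight $e$. Give $e$ a velocity with law $M$, and move away from $e$. At a collision reached through a flight of velocity $v$, choose $(v_*,\omega)$ with measure $B\,M(v_*)\,dv_*d\omega$. Give $v_*$ to the other flight on the same time side of the collision, and $v',v_*'$ to the two continuations.

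**Lemma 2.** *The resulting measure on velocities does not depend on $e$. It equals the measure given by the two products in (1).*

*Proof.* By (F1), moving the root across one collision changes nothing. Root at a flight entering the last collision. The measure is then $B\,d\omega$ times the product of the rooted measures of the two histories joined there. Use induction. ∎

Define a branching process with types $\xi=(r,v)\in D=(0,1]\times\mathbb R^d$. An individual is a flight of velocity $v$, followed in one time direction, with time $rt$ left before the end of $[0,t]$. With probability $e^{-t\nu(v)r}$ it reaches that end and has no children. Otherwise it collides and has three children, with sub-probability law
$$\mathcal E_t[F](r,v)=t\int_0^re^{-t\nu(v)(r-r')}\iint F\big((r',v'),(r',v_*'),(1-r',v_*)\big)\,B\,M(v_*)\,dv_*\,d\omega\,dr'.$$
The third child reverses the time direction.

Let $V$ be the total number of collisions. Started from $(1,v)$, the process explores a history of size $V+1$ from the final flight of a marked particle. The exponential in (1) is the product of the free-flight factors, and a marked history of size $k$ has $k!$ labellings. So Lemma 2 gives, for label-independent $F\ge0$,
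$$\int\sum_{i\le|H|}F(H,i)\,d\mathfrak n_t=\int\mathbb E_{(1,v)}[F;\,V<\infty]\,M(v)\,dv.\tag{3}$$
In particular,
$$kn_k(t)=\int\mathbb P_{(1,v)}(V=k-1)M\,dv,\qquad\rho(t)=\int\mathbb P_{(1,v)}(V=\infty)M\,dv .$$

Given the initial position of particle 1, a history defines paths of point particles, with $i$ and $j$ at the same place at time $t_{ij}$.

**Lemma 3.** *For $\mathfrak n_t$-almost every history, distinct flights meet only at a common collision.*

*Proof.* Lift the paths to $\mathbb R^d$. The relative position of two flights runs over a line segment, which meets each sphere in at most two points. Since $\mathfrak n_t$ is rotation invariant, it almost surely contains no nonzero lattice point.

It remains to exclude meetings in $\mathbb R^d$. Adjacent flights have different velocities by (F2). For non-adjacent flights, let $w_0,\dots,w_j$, $j\ge2$, be the velocities along the tree path between them, and $t_1,\dots,t_j$ the collision times on it. The relative position at time $s$ is $\sum_l(s-t_l)(w_l-w_{l-1})$. A meeting therefore requires
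$$\sum_lt_l(w_l-w_{l-1})\in\mathbb R\,(w_j-w_0).$$
Root at the flight of velocity $w_1$. By Lemma 2 and (F2), $w_1-w_0$ and $w_2-w_1$ are almost surely linearly independent. The velocities depend on the times only through their order. So the condition confines $(t_1,\dots,t_j)$ to a proper subspace. ∎

## 3. Avoidance probabilities for all times

We write $\Gamma^\varepsilon\to\Gamma$ if the time intervals are fixed and the parameters $y,w$ converge.

**Proposition 4.** *Let $\Gamma$ be a transversal family in $[0,T]$. Let $Z$ be a finite, possibly empty, set of one-particle states whose free lines over $[0,T]$ meet neither each other nor $\Gamma$. If $\Gamma^\varepsilon\to\Gamma$ and $Z^\varepsilon\to Z$, then*
$$P_N(\mathbf z\cup Z^\varepsilon\text{ avoids }\Gamma^\varepsilon)\to e^{-\Lambda(\Gamma)}.$$

The spheres $Z^\varepsilon$ take part in the dynamics. As in [3], a bound supplied by equilibrium lets us restart a short-time argument indefinitely.

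*Proof.* Constants may depend on $\Gamma$. Let $\mathcal A_s$ be the indicator that a state, started at time $s$, avoids $\Gamma^\varepsilon$ on $[s,T]$. Put
$$g_s^N(Z)=E_N\mathcal A_s(\mathbf z\cup Z),\qquad G(s)=e^{-\Lambda(\Gamma|_{[s,T]})}.$$
Call $Z$ *$s$-good* if its free lines, started at time $s$, meet neither each other nor $\Gamma$ on $[s,T]$. Let $\|Z\|=1+\sum_i(1+|v_i|^2)$. For $R\ge1$ set
$$\delta(s,R)=\sup\limsup\big|g_s^N(Z^\varepsilon)-G(s)\big|\le1 .$$
The supremum is over all $s$-good $Z$ with $\|Z\|\le R$, all Boltzmann–Grad sequences $(N,\varepsilon)$, and all approximations $\Gamma^\varepsilon,Z^\varepsilon$. Lemma 1 gives $\delta(T,\cdot)=0$. We show that $\delta\equiv0$.

*Step 1: one incoming sphere.* Fix such a $Z$ and $J=[s,s+h]\subset[0,T]$. Let $\Sigma$ consist of $\Gamma|_J$ and the free lines of $Z$ over $J$. Define $\Sigma^\varepsilon$ likewise.

Let $\Theta$ be the set of $\vartheta=(\sigma,u,\omega,v)$, where $\sigma\in\Sigma$ has velocity $w$, $u$ is a time in its interval, and $(w-v)\cdot\omega>0$. Give $\Theta$ the measure
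$$d\vartheta=B(w-v,\omega)M(v)\,du\,d\omega\,dv,$$
of total mass $\Lambda(\Sigma)\le CRh$. Let $z(\vartheta)$ be the state at time $s$ of the free sphere of velocity $v$ located at $\sigma^\varepsilon(u)+\varepsilon\omega$ at time $u$.

Let $\Theta^\varepsilon$ consist of the $\vartheta$ such that:

- the first contact of this free sphere with $\Sigma^\varepsilon$ occurs at time $u$, and with $\sigma^\varepsilon$ only;
- if $\sigma$ is a line of $Z$, the isolated system $Z^\varepsilon\cup z(\vartheta)$ has exactly one collision in $J$ and avoids $\Gamma^\varepsilon$ there.

On $\Theta^\varepsilon$ the map $\vartheta\mapsto z$ is injective. The collision-cylinder formula gives $M\,dz=\varepsilon^{d-1}d\vartheta$, with $w^\varepsilon$ in place of $w$.

Let $Z_\varepsilon^-$ be the free evolution of $Z^\varepsilon\cup z(\vartheta)$ to time $s+h$. If $\sigma$ is a line of $Z$, let $Z_\varepsilon^+$ be its evolution with the collision.

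For almost every $u$, no other segment of $\Sigma$ passes through $(u,\sigma(u))$. By (F2) and (F3), almost every $\vartheta$ therefore lies in $\Theta^\varepsilon$ for small $\varepsilon$, and $Z^\pm_\varepsilon$ converge to $(s+h)$-good states. These have norm at most $R+1+|v|^2$.

*Step 2: an almost complete list of cases.* Let $\Sigma(\vartheta)$ consist of $\Sigma^\varepsilon$, the free line of $z(\vartheta)$ over $J$, and the two outgoing segments if there is a collision. Then $\Lambda(\Sigma(\vartheta))\le Ch(R+|v|)$.

Let $\Omega_0$ be the event that the gas $\mathbf z$ avoids $\Sigma^\varepsilon$. For $1\le i\le N$, let $\Omega_i$ be the event that $z_i=z(\vartheta)$ for some $\vartheta\in\Theta^\varepsilon$ and that $\mathbf z\setminus z_i$, evolving alone, avoids $\Sigma(\vartheta)$.

On $\Omega_i$, sphere $i$ is the only sphere of $\mathbf z$ to touch $\Sigma^\varepsilon$. So these events are disjoint. By Lemma 1 and (2),
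$$P_N(\Omega_0)\ge1-\Lambda(\Sigma)-o(1),\qquad\sum_{i\ge1}P_N(\Omega_i)\ge\Lambda(\Sigma)-CR^2h^2-o(1).$$
Together they cover all but $CR^2h^2+o(1)$ of the probability.

*Step 3: a recursion.* Let $Z_h^\varepsilon$ be the free evolution of $Z^\varepsilon$ to time $s+h$. Compare
$$F=\mathcal A_s(\mathbf z\cup Z^\varepsilon),\qquad F'=\mathcal A_{s+h}(\Phi_h\mathbf z\cup Z_h^\varepsilon).$$
For small $\varepsilon$ they agree on $\Omega_0$. On $\Omega_i$, with $\mathbf z'=\mathbf z\setminus z_i$,
$$F=1_{\sigma\text{ a line of }Z}\;\mathcal A_{s+h}(\Phi_h\mathbf z'\cup Z_\varepsilon^+),\qquad F'=\mathcal A_{s+h}(\Phi_h\mathbf z'\cup Z_\varepsilon^-).$$
Apply (2). By Lemma 1, dropping the requirement that $\mathbf z'$ avoid $\Sigma(\vartheta)$ costs another $CR^2h^2+o(1)$. Since $\Phi_h$ preserves the Gibbs measures,
$$g_s^N(Z^\varepsilon)=g_{s+h}^N(Z_h^\varepsilon)+\int_{\Theta^\varepsilon}\Big[1_{\sigma\text{ a line of }Z}\,g_{s+h}^{N-1}(Z_\varepsilon^+)-g_{s+h}^{N-1}(Z_\varepsilon^-)\Big]d\vartheta+O(R^2h^2)+o(1).$$
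If every $g_{s+h}$ is replaced by $G(s+h)$, the main terms tend to $G(s+h)(1-\Lambda(\Gamma|_J))=G(s)+O(h^2)$. Fatou's lemma now gives
$$\delta(s,R)\le\delta(s+h,R)+CRh\int(1+|v|)\,\delta(s+h,R+1+|v|^2)\,M\,dv+CR^2h^2.\tag{4}$$

*Step 4: iteration.* Put $\|\delta(s)\|_a=\sup_Re^{-aR}\delta(s,R)$. For $a\in[\frac18,\frac14]$, the right side of (4) is at most
$$\|\delta(s+h)\|_a\,e^{aR}(1+C_1Rh)+CR^2h^2 .$$
Hence $\|\delta(s)\|_{a+C_1h}\le\|\delta(s+h)\|_a+Ch^2$.

Suppose $\delta(s_0,\cdot)=0$. Iterate from $a=\frac18$ and let $h\to0$. This gives $\delta(s,\cdot)=0$ whenever $0\le s_0-s\le1/(8C_1)$. Finitely many repetitions reach $s=0$. ∎

## 4. Finite clusters

**Proposition 5.** *Let $F$ be a bounded measurable symmetric function of $k$ velocities, evaluated at time $t$. The sum of $F$ over the $t$-clusters of size $k$, divided by $N$, converges in $L^2$ to $\int_{|H|=k}F\,d\mathfrak n_t$.*

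*Proof.* A set of spheres is a cluster exactly when its isolated motion is connected and the remaining gas, evolving alone, avoids its flights. By (2), the expectation in question is
$$(1+o(1))\frac{N^{k-1}}{k!}\int1_{Z\text{ connected}}\;F\;P_{N-k}(\mathbf z\text{ avoids the flights of }Z)\,M^{\otimes k}dZ .$$

We change variables as in [5]. A connected $Z$ has $k-1$ collisions that join previously unconnected groups. With the initial velocities, they form a history $H$.

Conversely, $x_1$ and $H$ determine $Z$. Before such a collision the two groups move independently, and $(t_{ij},\omega_{ij})$ fixes their relative translation, with Jacobian $\varepsilon^{d-1}B$. The powers of $\varepsilon$ cancel $N^{k-1}$. Even with recollisions, energy conservation bounds each $B$ by $2(\sum|v_i|^2)^{1/2}$. So dominated convergence applies.

Suppose all the factors $B$ in (1) are positive and $H$ satisfies Lemma 3. For small $\varepsilon$, the true motion is the point-particle motion with each path shifted by $O(\varepsilon)$. By Proposition 4, the avoidance probability tends to the exponential in (1).

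If some factor $B$ vanishes, apply the same reasoning to the two groups before the first such collision. The integrand then vanishes for small $\varepsilon$, almost everywhere. So the mean converges.

For the second moment, repeat the argument with two distinct clusters. For almost every relative position, their point-particle paths do not meet. Proposition 4 then gives the product of the two exponentials. The diagonal terms contribute $O(1/N)$, so the variance tends to zero. ∎

This proves the first assertion of Theorem A.

## 5. The critical time

Let $W(v)=e^{|v|^2/8}$. Let $X$ be the space of continuous $g$ on $D$ such that $g/W$ vanishes at infinity, that is, as $r\to0$ or $|v|\to\infty$. Its norm is $\sup|g|/W$.

Write $g_1,g_2,g_3$ for the values of $g$ at the three children. A *weight* is a triple $c=(c_1,c_2,c_3)$, each entry a product of bounded Borel functions of single children. Define
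$$\mathcal T_t[c]g=\mathcal E_t[c_1g_1+c_2g_2+c_3g_3],\qquad\mathcal T_t=\mathcal T_t[1,1,1],$$
$$\Psi(q,\zeta,t)=\mathcal E_t\big[1-\zeta(1-q_1)(1-q_2)(1-q_3)\big].$$
In (a) and (b) below, $t$ may be complex with $\operatorname{Re}t>0$.

**Lemma 6.**

(a) *$\mathcal T_t[c]$ maps $\{g\text{ Borel}:|g|\le W\}$ into a compact subset of $X$. Also $\|\mathcal T_t\|\to0$ as $t\downarrow0$.*

(b) *$\Psi$ is holomorphic from $X\times\mathbb C\times\{\operatorname{Re}t>0\}$ to $X$.*

(c) *If all $c_j>0$, the spectral radius of $\mathcal T_t[c]$ is a positive, algebraically simple eigenvalue. It has an everywhere positive eigenfunction and a strictly positive eigenfunctional.*

(d) *Suppose this spectral radius is at most $1$. If $|c_j'|\le c_j$ for all $j$ and $|c_3'|<c_3$, then $I-\mathcal T_t[c']$ is invertible.*

*Proof.* (a) For real $t$ and $|g|\le W$, we have $|\mathcal T_t[c]g|\le C(1-e^{-t\nu r})\,\eta(v)W(v)$, where
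$$\eta(v)=\iint\frac B{\nu(v)}\Big(\frac1{W(v_*')}+\frac1{W(v')}+\frac1{W(v)}\Big)W(v_*)M(v_*)\,dv_*\,d\omega .$$
This uses $W(v')W(v_*')=W(v)W(v_*)$. For complex $t$, use $|\mathcal E_tF|\le\frac{|t|}{\operatorname{Re}t}\mathcal E_{\operatorname{Re}t}|F|$.

The function $\eta$ is radial, and $B/\nu\le C(1+|v_*|)$. As $v\to\infty$ along a ray, $|v'|$ and $|v_*'|$ tend to infinity for almost every $\omega$. So $\eta$ is bounded and tends to zero. This gives uniform decay at infinity in $D$, and $\|\mathcal T_t\|\to0$.

For equicontinuity, integrate in the variables $(r',u,\omega)$ with $u=v_*-v$. Each child has velocity $v+\pi_j(u,\omega)$, and by (F2) each map $\pi_j$ preserves absolute continuity. Translations are continuous in $L^1$, so a bounded Borel function of one child is continuous in $v$, locally in measure.

The integrand multiplying $(g/W)_j$ is therefore continuous in $(r,v)$ with values in $L^1(dr'\,du\,d\omega)$. The same holds after pushing it forward by $\pi_j$ and translating by $v$. This gives equicontinuity, uniformly in $g$. Apply Arzelà–Ascoli.

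(b) $\Psi$ is a sum of multilinear terms. They are bounded in the weighted norm, because $W_1W_2W_3=W(v)W(v_*)^2$ and $\iint B\,W(v_*)^2M(v_*)\le C\nu$. By (a) they take values in $X$ for bounded arguments, hence by density for all arguments. They are locally bounded and pointwise holomorphic, hence holomorphic.

(c) Let $g\in X$ be nonnegative and nonzero. Then $\mathcal E_t[c_3g_3]>0$ for all $v$ and all $r$ near $1$. A second application gives a function positive everywhere. So $\mathcal T_t[c]$ is a compact, positive, irreducible operator on a Banach lattice. For such operators, (c) is de Pagter's theorem [7] together with [18, Theorem V.5.2].

(d) If $g=\mathcal T_t[c']g\ne0$, then
$$\mathcal T_t[c]|g|-|g|\ge\mathcal E_t\big[(c_3-|c_3'|)|g_3|\big]\ge0,$$
and the middle term is positive at $r=1$. Applying the eigenfunctional gives a contradiction. Conclude by the Fredholm alternative. ∎

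Let $\lambda(t)$, $\phi_t$, $\ell_t$ be the eigenvalue, eigenfunction and eigenfunctional of $\mathcal T_t$ from (c), with $\ell_t\phi_t=1$. By perturbation theory for simple eigenvalues, they can be chosen locally holomorphic in $t$. **Define**
$$t_c=\inf\{t>0:\lambda(t)\ge1\}.$$
By (a), $t_c>0$.

**Lemma 7.** *If $\lambda(t)\le1$, then $t<\tau$. If $\lambda(t)=1$, then $t\ge1/(\kappa\sqrt{2d})$.*

*Proof.* For $s\in[0,t]$ put $\varphi(s,v)=\phi_t(s/t,v)$, $\check\varphi(s,v)=\varphi(t-s,v)$ and $p=\varphi+\check\varphi$. Then $\varphi(0,\cdot)=0$. If $\lambda\le1$, differentiating the eigenvalue equation gives
$$\partial_s\varphi\ge\mathcal L\varphi+Kp,\qquad-\partial_s\check\varphi\ge\mathcal L\check\varphi+Kp,\tag{5}$$
with equality if $\lambda=1$ and strict inequality otherwise.

Keeping only the third child shows that $\varphi\ge C^{-1}e^{-t\nu}$ for $s\ge t/2$. So $C^{-1}e^{-t\nu}\le p\le CW$, and all integrals below converge.

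Let $y=\varphi/p$. Number the velocities $v,v_*,v',v_*'$ by $e=1,\dots,4$, and let $p_e$ be the corresponding values of $p$. Put
$$y_1=1-y(v),\quad y_2=1-y(v_*),\quad y_3=y(v'),\quad y_4=y(v_*').$$
Their sum is $Y=2+\Delta y$. Insert (5) into $\partial_sy=(\check\varphi\,\partial_s\varphi-\varphi\,\partial_s\check\varphi)/p^2$ and symmetrize by (F1):
$$\frac d{ds}\langle y,1\rangle\ge\frac12\int\Big(\sum_{e,e'}y_ey_{e'}\frac{p_{e'}}{p_e}-Y\Big)dQ\ge\frac12\int(Y^2-Y)\,dQ=\frac1\tau+\frac12\int(\Delta y)^2dQ .$$
The second inequality is $x+1/x\ge2$. Since $y(0,\cdot)=0$ and $y(t,\cdot)=1$, we get $t\le\tau$.

Equality would force $\lambda=1$, $p=p(s)$ independent of $v$, and $\Delta y=0$. Then $\mathcal L\varphi=0$, and (5) gives $p(t)=\varphi(t,v)=\nu(v)\int_0^tp$. This is impossible because $\nu$ is not constant.

Now let $\lambda=1$ and use $L^2(M)$ norms. Since $\mathcal L\le0$, (5) gives
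$$\|\varphi(s)\|\le\|K\|\int_0^s\|p\|,\qquad\|\check\varphi(s)\|\le\|K\|\int_s^t\|p\|.$$
Adding and integrating yields $t\|K\|\ge1$. The Hilbert–Schmidt norm of $K$ is $\kappa\sqrt{2d}$. ∎

Thus $\lambda(t_c)=1$, and $t_c$ obeys the bounds in Theorem B.

For $|\zeta|\le1$ put $f_{\zeta,t}(\xi)=\mathbb E_\xi[\zeta^V;V<\infty]$ and $q_{\zeta,t}=1-f_{\zeta,t}$. Conditioning on the first collision gives $q=\Psi(q,\zeta,t)$. In particular $q\in X$, by Lemma 6(a).

**Lemma 8.** *Let $t_0\le t_c$. Then $q_{1,t_0}=0$, and $q_{\zeta,t}\in X$ is jointly continuous at every $(\zeta_0,t_0)$ with $|\zeta_0|\le1$. If $|\zeta_0|=1$ and $(\zeta_0,t_0)\ne(1,t_c)$, it extends holomorphically to a neighbourhood of $(\zeta_0,t_0)$.*

*Proof.* Suppose $q=q_{1,t_0}\ne0$. Since $q\ge\mathcal E_{t_0}[q_3]$, we have $q>0$ everywhere. But $q=\mathcal T_{t_0}[1,f_1,f_1f_2]q$ with $f=1-q<1$. This contradicts Lemma 6(d).

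The function $\mathbb P_\xi(V=k)$ is obtained from those with smaller $k$ by the multilinear maps in Lemma 6(b). So each tail $\mathbb P_\xi(V>k)$ belongs to $X$ and is continuous in $t$. At $t_0$ these tails decrease to zero, in norm by Dini's theorem. They bound the error made by truncating the power series for $q$. This proves joint continuity.

Finally, $D_q\Psi=\mathcal T_t[\zeta f_2f_3,\zeta f_1f_3,\zeta f_1f_2]$. If $\zeta_0\ne1$, then $|f|<1$, since $V=0$ and $V=1$ both have positive probability. So $I-D_q\Psi$ is invertible by Lemma 6(d). If $\zeta_0=1$ and $t_0<t_c$, it is invertible because $\lambda(t_0)<1$. Apply the implicit function theorem. By continuity, its solution agrees with $q$. ∎

Cauchy's estimate now gives, locally uniformly in $t\in(0,t_c)$,
$$\mathbb P_{(r,v)}(V=k)\le CW(v)e^{-k/C}.\tag{6}$$

## 6. The Riccati equation and the proof of Theorem B

### Rank-one blow-up

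For $t<t_c$ and bounded $g$, put $S_tg(v)=\mathbb E_{(1,v)}H(g)$. By (3),
$$\langle f,S_tg\rangle=\int H(f)H(g)\,d\mathfrak n_t .$$

**Lemma 9.** *For $0<t<t_c$,*
$$\frac d{dt}\langle g,S_tg\rangle=\langle S_tg,KS_tg\rangle+2\langle S_tg,\mathcal Lg\rangle-2\langle g,\mathcal Lg\rangle.\tag{7}$$

*Proof.* Let $F$ be a bounded symmetric function of the final velocities, vanishing for large sizes. Splitting (1) at the last collision gives
$$\frac d{dt}\int F\,d\mathfrak n_t=\frac12\iint\sum_{i\le|H|,\,j\le|\tilde H|}\int F(H'')\,B\,d\omega\;d\mathfrak n_t(H)\,d\mathfrak n_t(\tilde H)-\int F(H)\,H(\nu)\,d\mathfrak n_t .$$
Here $H''$ is formed by colliding particle $i$ of $H$ with particle $j$ of $\tilde H$. By (3) and (6), the identity extends to $F=H(g)^2$.

Since $V<\infty$ almost surely, (3) gives $H(\nu)=\int\sum_{i,j}\int B\,d\omega\,d\mathfrak n_t(\tilde H)$. So the two terms combine, with integrand $F(H'')-F(H)-F(\tilde H)$.

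Now $H''(g)=H(g)+\tilde H(g)+\Delta g$. By (3), the derivative equals
$$\frac12\int\Big[2S_tg(v)\,S_tg(v_*)+2\big(S_tg(v)+S_tg(v_*)\big)\Delta g+(\Delta g)^2\Big]dQ .$$
By (F1), this is (7). ∎

We next show that $S_t$ is meromorphic at $t_c$. Apart from the marked particle, the final velocities belong to the childless individuals reached after an odd number of reversals. Put $\hat g(r,v)=e^{-t\nu(v)r}g(v)$ and $\mathcal T_t^-=\mathcal T_t[1,1,-1]$. Summing over generations gives
$$S_tg=g+\tfrac12\Big[(I-\mathcal T_t)^{-1}\mathcal T_t\hat g-(I-\mathcal T_t^-)^{-1}\mathcal T_t^-\hat g\Big](1,\cdot).\tag{8}$$

Write $\phi=\phi_{t_c}$ and $\ell=\ell_{t_c}$. The operator $I-\mathcal T_{t_c}^-$ is invertible. Indeed, a real nonzero fixed point $u$ would satisfy $|u|\le\mathcal T_{t_c}|u|$. Applying $\ell$ forces equality, so $|u|$ is a positive multiple of $\phi$. Since $D$ is connected, $u$ is a multiple of $\phi$. But $\mathcal T_{t_c}^-\phi<\phi$.

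Near $t_c$ we have
$$(I-\mathcal T_t)^{-1}=\frac{\phi_t\otimes\ell_t}{1-\lambda(t)}+\text{a holomorphic term}.$$
Since $\lambda<1$ before $t_c$, we have $1-\lambda(t)\sim\lambda_1(t_c-t)^j$ for some $\lambda_1>0$ and integer $j\ge1$.

By (8), $\langle f,S_tg\rangle$ has a pole of order at most $j$. The coefficient of $(t_c-t)^{-j}$ is $\langle f,\phi(1,\cdot)\rangle$ times a linear functional of $g$. This coefficient is symmetric in $f,g$ and positive at $f=g=1$. Hence it equals $\langle f,\theta\rangle\langle g,\theta\rangle$, where $\theta$ is a positive multiple of $\phi(1,\cdot)$.

As in [9], compare leading Laurent coefficients in the Riccati equation. Take $g=1$ in (7), so that $\mathcal Lg=0$. This gives
$$jA\,(t_c-t)^{-j-1}\sim A\,\langle\theta,K\theta\rangle\,(t_c-t)^{-2j}.$$
Since $\langle\theta,K\theta\rangle>0$, we conclude that
$$j=1,\qquad\langle\theta,K\theta\rangle=1,\qquad\lambda'(t_c)=\lambda_1>0.\tag{9}$$
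This proves part 2.

### Reduction to one dimension

Define the positive constants
$$\alpha=\ell(\mathcal E_{t_c}1),\qquad\beta=\langle\phi(1,\cdot),1\rangle,\qquad\gamma=\ell\big(\mathcal E_{t_c}[\phi_1\phi_2+\phi_1\phi_3+\phi_2\phi_3]\big),$$
where the subscripts $1,2,3$ refer to the children. For $t<t_c$ we have $\mathbb E_\xi V=(I-\mathcal T_t)^{-1}\mathcal E_t1$. Comparison with part 2 gives $A=\alpha\beta/\lambda_1$.

The eigenvalue $1$ of $\mathcal T_{t_c}$ is algebraically simple. So the equation
$$U=a\phi_t+(I-\phi_t\otimes\ell_t)\Psi(U,\zeta,t)$$
has a unique small holomorphic solution $U(a,\zeta,t)$ near $(0,1,t_c)$. It satisfies $\ell_tU=a$ and $U(a,1,t)=a\phi_t+O(a^2)$.

The small fixed points of $\Psi$ are exactly those $U$ for which $F:=\ell_t\Psi(U,\zeta,t)-a$ vanishes. Expanding $\Psi$ gives
$$F(0,1,t)=0,\qquad F_a(0,1,t)=\lambda(t)-1,$$
$$F_{aa}(0,1,t_c)=-2\gamma,\qquad F_\zeta(0,1,t_c)=-\alpha .$$
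So $F=0$ can be solved for $\zeta$. With $\delta=t-t_c$, (9) gives
$$\zeta=\hat\zeta(a,t)=1+\frac{\lambda_1\delta a-\gamma a^2}\alpha+O\big(|a|(|a|+|\delta|)^2\big).$$

For real $t$, this function of $a$ has a nondegenerate maximum at $a_*(t)=\lambda_1\delta/(2\gamma)+O(\delta^2)$. Its value there is
$$R(t)=1+b\delta^2+O(|\delta|^3)\ge1,\qquad b=\frac{\lambda_1^2}{4\alpha\gamma}.$$
Write $1-\hat\zeta/R=w^2$. Here $w=(a-a_*)\big(\sqrt{\gamma/\alpha}+O(|a|+|\delta|)\big)$ is a holomorphic coordinate replacing $a$.

By Lemma 8, $q_{\zeta,t}$ is one of these fixed points when $|\zeta|<1$ and $(\zeta,t)$ is near $(1,t_c)$. So it corresponds to $w=\pm\sqrt{1-\zeta/R(t)}$. The sign is constant in $\zeta$ by continuity. It is $+$, because $a=\ell_tq_{\zeta,t}$ decreases for real $\zeta$.

Consider
$$P(\zeta,t)=\sum_kkn_k(t)\zeta^{k-1}=1-\langle q_{\zeta,t}(1,\cdot),1\rangle .$$
Near $\zeta=1$ it is a holomorphic function of $(w,t)$. Near every other point of the unit circle it extends by Lemma 8. By compactness there is $\eta>0$ such that, for all real $t$ near $t_c$, it is holomorphic on $\{|\zeta|<1+\eta\}\setminus[R(t),\infty)$. On this set, uniformly in $t$,
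$$P=P_0(t)-P_1(t)w+P_2(t)w^2+O(|w|^3),\qquad P_1(t_c)=\beta\sqrt{\alpha/\gamma}.$$

The transfer theorem [8, Theorem VI.3] bounds the $k$th coefficient of such a remainder by $CR^{-k}k^{-5/2}$. Its constant depends only on the domain and on the bound for the remainder. With the binomial series for $w$, this gives
$$kn_k(t)=\frac{P_1(t)}{2\sqrt\pi}\,k^{-3/2}R(t)^{1-k}\big(1+O(1/k)\big).$$
This is part 3, with $\psi=\log R$ and $c=RP_1/(2\sqrt\pi)$. The square-root reduction follows the Drmota–Lalley–Woods scheme [8, Section VII.6].

### The function $\rho$

By Lemma 8, $\rho=0$ on $(0,t_c]$. For small $\delta>0$, let $\zeta\uparrow1$ above. Then $w\to\sqrt b\,\delta+O(\delta^2)$, so $a\to\lambda_1\delta/\gamma+O(\delta^2)$. Thus
$$\rho(t)=\beta\lambda_1\delta/\gamma+O(\delta^2)=4Ab\,\delta+O(\delta^2).$$

The process started from $(r,v)$ can be realized by exploring from time $0$ on the whole time axis, and stopping flights when they leave $[-(1-r)t,rt]$. This interval grows with $t$. So $q_{1,t}$ and $\rho(t)$ are nondecreasing, and $\rho(t)>0$ for all $t>t_c$.

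As a nondecreasing function and an infimum of the continuous functions $1-\sum_{k<m}kn_k$, $\rho$ is right-continuous.

For left-continuity at $t>t_c$, let $q=q_{1,t}$ and $\bar q=\lim_{s\uparrow t}q_{1,s}\le q$. By dominated convergence, $\bar q$ is a nonzero fixed point of $\Psi(\cdot,1,t)$. So it lies in $X$ and is positive everywhere. With $f=1-q$ and $\bar f=1-\bar q$, we have $0<f\le\bar f<1$ and
$$\bar q=\mathcal T_t[\bar f_2\bar f_3,\bar f_3,1]\,\bar q,\qquad q-\bar q=\mathcal T_t[\bar f_2\bar f_3,f_1\bar f_3,f_1f_2]\,(q-\bar q).$$
The first operator has a positive fixed point, so its spectral radius is $1$ by Lemma 6(c). Lemma 6(d) then gives $q=\bar q$. Theorem B is proved. ∎

## 7. The giant cluster

Proposition 5 shows that a fraction $\rho(t)$ of the spheres lie in large clusters. We must show that almost all of them lie in the same one.

The idea is that mergers of large clusters are rare, whereas one extra sphere could cause such a merger if large clusters coexisted. This is in the spirit of uniqueness proofs in percolation [1]. The criterion (12) that we reach is a time-integrated form of van der Hofstad's [12].

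### Bridges

Let $\mathbf z$ be a gas of $N$ spheres. An extra sphere with initial state $z$ is a *bridge from $i$ to $j$ at time $t$* if, on $[0,t]$:

- in $\mathbf z\cup z$, the extra sphere collides exactly once, with $i$, at a time $u<t$;
- the next collision of $i$ is with $j$, at time $t$;
- apart from these two, the collisions of $\mathbf z\cup z$ are exactly those of $\mathbf z$.

Fix $T$ and $m\ge2$. Let $\mathcal D_m(t;i,j)$ be the event that $i$ and $j$ lie in distinct $t$-clusters of $\mathbf z$, both of size at least $m$. Call the bridge an *$m$-bridge* if this event holds and $t\le T$.

Among $N+1$ spheres, a cluster of size at least $m$ is created from two clusters of size below $m$ at most $(N+1)/m$ times, since these creations involve disjoint sets of spheres. So at most $(N+1)/m$ collisions merge two clusters of size at least $m$.

An $m$-bridge is the previous collision partner of one of the two spheres in such a collision. Hence at most $2(N+1)/m$ spheres are $m$-bridges for the others. By symmetry and (2),
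$$\int P_N(z\text{ is an }m\text{-bridge})\,M\,dz\le\frac2m.\tag{10}$$

We now parametrize some of the bridges. Let $(x_i,v_i)$ and $(x_j,v_j)$ be the states in $\mathbf z$ at time $t$. Let $y\in[-\frac12,\frac12)^d$ represent $x_j-x_i$. For $\vartheta=(s,\omega',\eta)\in(0,t)\times S^{d-1}\times\mathbb R^d$, put
$$u=t-s,\qquad w=v_i+\frac{y-\varepsilon\omega'}s,\qquad a=|w-v_i|,$$
$$\omega=\frac{v_i-w}a,\qquad v=(w\cdot\omega)\omega+\eta^\perp .$$
Here $\perp$ denotes projection on $\omega^\perp$.

Send in a sphere with velocity $v$ that reaches $x_i-sv_i+\varepsilon\omega$ at time $u$. If nothing interferes, it gives $i$ the velocity $w$, and $i$ touches $j$ at time $t$ with normal $\omega'$. Say that $\vartheta$ *succeeds* if this produces a bridge with these collision times.

A bridge determines $i,j,t,s,\omega'$ and $\eta^\perp$. The successive changes of variables are
$$dz=\varepsilon^{d-1}a\,du\,d\omega\,dv,\qquad d\omega\,dv=a^{1-d}\,dw\,dv^\perp,$$
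$$dw=\varepsilon^{d-1}s^{-d}B(w-v_j,\omega')\,dt\,d\omega'\quad\text{at fixed }u .$$
With $M_1$ the one-dimensional Gaussian density, define
$$J^\varepsilon=a^{2-d}s^{-d}B(w-v_j,\omega')\,M_1(w\cdot\omega)M(\eta),\qquad\mathcal W_t(i,j)=\int J^\varepsilon\,1_{\vartheta\text{ succeeds}}\,d\vartheta .$$
Then (10) implies
$$N(N-1)\varepsilon^{2(d-1)}\int_0^TE_N\big[1_{\mathcal D_m(t;1,2)}\,\mathcal W_t(1,2)\big]\,dt\le\frac2m.\tag{11}$$

### Almost every pair can be bridged

**Lemma 10.** *For every $t>0$, $\ \lim_{c\downarrow0}\limsup_NP_N(\mathcal W_t(1,2)<c)=0$.*

*Proof.* Apply (2) at time $t$. By Fatou's lemma, it suffices to prove the claim for almost every fixed state $Z$ of spheres $1,2$ at time $t$, the others having state $\mathbf z'\sim P_{N-2}$. We run the dynamics backwards from $t$. Lemma 1 and Proposition 4 apply by reversibility.

Fix $h<t/2$ and restrict $\vartheta$ to $\Theta=[h/2,h]\times S^{d-1}\times\{|\eta|\le1\}$. On $\Theta$, $J^\varepsilon$ converges uniformly to a bounded function $J$ with positive integral.

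Let $\Gamma^\varepsilon(\vartheta)\to\Gamma(\vartheta)$ consist of three segments: the extra sphere before $u$, the extra sphere after $u$, and the deflected sphere $1$.

For almost every $(Z,\vartheta)$, the limit segments and the free lines of $Z$ meet only as planned at the two collisions. Indeed, at $\varepsilon=0$ and for fixed $s,v_1$, the pair $(v,\omega)$ has a density when $(y,\eta)$ has one. So (F2) and (F3) apply at the first collision, and then (F3) applies to $v_2$.

For almost every pair $\vartheta,\tilde\vartheta$, the six segments of $\Gamma(\vartheta)\cup\Gamma(\tilde\vartheta)$ have distinct velocities. This union is therefore transversal.

For $\delta<h/4$, obtain $\Gamma_\delta^\varepsilon(\vartheta)$ by deleting the times within $\delta$ of $u$ or $t$. Define:

- $I(\vartheta)$, the indicator that $\mathbf z'\cup Z$ avoids $\Gamma^\varepsilon_\delta(\vartheta)$;
- $I'(\vartheta)$, the indicator that $\mathbf z'$ alone fails to avoid the deleted pieces;
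- $\Omega$, the event that $\mathbf z'$ alone avoids the lines of $Z$ on $[t-2h,t]$.

On $\Omega$, spheres $1$ and $2$ are free during $[t-2h,t]$, and the others move as $\mathbf z'$ alone. If also $I=1$, $I'=0$ and $J>0$, then $\vartheta$ succeeds for small $\varepsilon$. Contacts with the other spheres, and contacts before time $u-\delta$, are excluded by $I$ and $I'$. The remaining unplanned contacts are excluded by the geometry above. Hence
$$\mathcal W_t(1,2)\ge1_\Omega\int_\Theta(I-I')J\,d\vartheta-o(1).$$

Apply Proposition 4 to $\Gamma_\delta(\vartheta)$ and to $\Gamma_\delta(\vartheta)\cup\Gamma_\delta(\tilde\vartheta)$. The resulting first and second moments show that, in probability,
$$\int_\Theta IJ\,d\vartheta\to\int_\Theta e^{-\Lambda(\Gamma_\delta(\vartheta))}J\,d\vartheta\ \ge\ c_h:=\int_\Theta e^{-\Lambda(\Gamma(\vartheta))}J\,d\vartheta>0 .$$

Lemma 1 gives $E\int I'J\le C_{h,Z}\,\delta+o(1)$ and $P(\Omega^c)\le2h(\nu(v_1)+\nu(v_2))+o(1)$. Use Markov's inequality and let $\delta\to0$:
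$$\limsup_NP\big(\mathcal W_t(1,2)<c_h/2\big)\le2h\big(\nu(v_1)+\nu(v_2)\big).$$
Finally let $h\to0$. ∎

### Proof of Theorem A

By (11), for every $c>0$,
$$\int_0^TP_N(\mathcal D_m(s;1,2))\,ds\le\frac{2+o(1)}{cm}+\int_0^TP_N(\mathcal W_s(1,2)<c)\,ds .$$
Lemma 10 therefore gives
$$\lim_{m\to\infty}\limsup_N\int_0^TP_N(\mathcal D_m(s;1,2))\,ds=0.\tag{12}$$

Let $U_m(s)$ be the fraction of spheres in $s$-clusters of size at least $m$. By Proposition 5, it converges in probability to $1-\sum_{k<m}kn_k(s)$, which decreases to $\rho(s)$ as $m\to\infty$. Since $L_1+L_2\le NU_m+2m$,
$$\frac{L_1(t)+L_2(t)}N\le\rho(t)+o_P(1).\tag{13}$$

Suppose that, along a subsequence, $L_1(t)/N\le\rho(t)-3\eta$ with probability at least $p$, for some $\eta,p>0$. By continuity, choose $t'<t$ with $\rho(t')>\rho(t)-\eta$.

Fix $m$. For large $N$, with probability at least $p/2$, both this bound and $U_m(t')\ge\rho(t)-2\eta$ hold. By monotonicity, we then have $U_m(s)-L_1(s)/N\ge\eta$ for all $s\in[t',t]$.

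The number of ordered pairs in distinct clusters of size at least $m$ is at least $N^2U_m(U_m-L_1/N)$. So the integral in (12), with $T=t$, is at least $(t-t')p\eta^2/2$ for every $m$ and all large $N$ in the subsequence. This contradicts (12).

Hence $L_1(t)/N\to\rho(t)$ in probability, and (13) gives $L_2(t)/N\to0$. ∎
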